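# The three-dimensional Navier–Stokes/Allen–Cahn system converges to a Brakke flow outside a Caffarelli–Kohn–Nirenberg set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish the global-in-time sharp-interface limit of the three-dimensional Navier–Stokes/Allen–Cahn system, for any initial velocity in $L^2$ and any initial phase of finite perimeter. The limit interface is an integral varifold, and the momentum equation and the phase transport equation hold globally. Brakke's inequality holds outside a closed set of vanishing one-dimensional parabolic Hausdorff measure. Outside this set the interface has locally bounded density ratios, and the fluid velocity is locally integrable on it to every power. In two dimensions the set is empty, which recovers and strengthens the theorem of Liu and Tonegawa.

## 1. Introduction

### 1.1 Setting

Let $\mathbb T=\mathbb R^3/(2\mathbb Z)^3$, $W(s)=(1-s^2)^2$, $\sigma=\int_{-1}^1\sqrt{2W}$ and $0<\varepsilon\le\frac14$. For a phase field $u$ put $w=-\varepsilon\Delta u+W'(u)/\varepsilon$ and
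$$
e=\frac1\sigma\Big(\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon\Big),\quad N=\frac\varepsilon\sigma\nabla u\otimes\nabla u,\quad a=\frac{w^2}{\sigma\varepsilon},\quad f=\frac{w\nabla u}\sigma .
$$
Then
$$
f=\operatorname{div}(eI-N),\qquad |N|\le2e,\qquad |f|^2\le 2ae. \tag{1.1}
$$
After absorbing $e$ into the pressure, the Navier–Stokes/Allen–Cahn system reads
$$
\partial_tv+v\cdot\nabla v-\Delta v+\nabla p=f,\qquad \operatorname{div}v=0,\qquad \partial_tu+v\cdot\nabla u=-w/\varepsilon. \tag{1.2}
$$
Its formal limit is a two-phase flow with surface tension whose interface has normal velocity $H+v^\perp$. Here $H$ is the mean curvature vector and $v^\perp$ is the normal part of $v$.

We write $k=\frac12|v|^2$. Spaces such as $L^2_tH^1_x$ refer to arbitrary bounded time intervals.

As in [CKN, LL], a *suitable weak solution* of (1.2) is a distributional solution of the initial value problem with $v,\nabla u\in L^\infty_tL^2_x\cap L^2_tH^1_x$, $|u|\le1$, and $p\in L^{3/2}_{t,x}$ of zero spatial mean, such that
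$$
\iint\phi(|\nabla v|^2+a)\le\int\phi(k+e)\Big|_{t=0}+\iint(k+e)\partial_t\phi+k\Delta\phi+\big((k+p)v+f+Nv\big)\cdot\nabla\phi \tag{1.3}
$$
for all $0\le\phi\in C_c^\infty(\mathbb T\times[0,\infty))$. Smooth solutions satisfy (1.3) with equality. Global suitable weak solutions exist for all smooth data with $|u|\le1$; see §3.1.

### 1.2 Previous results

- **Two dimensions.** Liu and Tonegawa [LT, Theorem 1.1] proved global convergence to an integral varifold solution satisfying the momentum equation, the phase transport equation and Brakke's inequality. They bound the maximal density ratio in $L^2$ in time, and the velocity in $L^2$ on the interface. Their proof uses a stream function and the criticality of the two-dimensional energy.
- **Three dimensions, smooth regime.** Hensel and Liu [HL], and Abels, Fei, Liu and Moser [AFLM], proved convergence for as long as the limit problem has a sufficiently smooth solution.
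- **Three dimensions, weak solutions.** Liu, Sato and Tonegawa [LST] treated shear-thickening fluids with exponent greater than $5/2$, which excludes Navier–Stokes. As reported in [LT, §1.3], Poiatti (2026) constructed De Giorgi-type solutions for Newtonian fluids by minimizing movements. His varifolds are rectifiable, but their integrality is left open and the motion law is encoded by a dissipation inequality.
- **Partial regularity.** The theorem of Caffarelli, Kohn and Nirenberg [CKN] was extended to systems of type (1.2) with fixed $\varepsilon$ by Lin and Liu [LL]. That result does not address the limit $\varepsilon\to0$.

### 1.3 New results

Let $E_0\subset\mathbb T$ have finite perimeter, let $\mu_0=|\nabla\mathbf 1_{E_0}|$, and let $v_0\in L^2(\mathbb T;\mathbb R^3)$ be divergence free. Take smooth data with $\operatorname{div}v_{\varepsilon,0}=0$, $|u_{\varepsilon,0}|\le1$ and
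$$
v_{\varepsilon,0}\to v_0\text{ in }L^2,\qquad u_{\varepsilon,0}\to2\cdot\mathbf 1_{E_0}-1\text{ in }L^1,\qquad e_\varepsilon(0)\,dx\rightharpoonup\mu_0 .
$$
Such data exist by the Modica–Mortola construction [M]. Let $(v_\varepsilon,p_\varepsilon,u_\varepsilon)$ be any suitable weak solutions with these data.

We identify a rectifiable varifold with its weight measure. We write $P$ for its tangent projection, $P^\perp=I-P$ and $v^\perp=P^\perp v$.

**Theorem 1 (global limit).** *Along a subsequence,*
$$
v_\varepsilon\to v\text{ in }L^2_{t,x},\qquad u_\varepsilon\to2\cdot\mathbf 1_{E(t)}-1\text{ in }L^1_{t,x},\qquad e_\varepsilon(t)\,dx\rightharpoonup\mu_t\text{ for a.e. }t.
$$
*The limits $v(t),E(t),\mu_t$ are defined for every $t\ge0$ and have initial values $v_0,E_0,\mu_0$. With $\mu=\mu_t\,dt$, the following hold.*

*(i) For a.e. $t$, $\mu_t$ is an integral $2$-varifold. Its mean curvature satisfies $H\in L^2(\mu)$, and $v\in L^1(\mu)$ on bounded time intervals. Moreover $|\nabla\mathbf 1_{E(t)}|\le\mu_t$ for every $t$, and $\mu_t\rightharpoonup\mu_0$ as $t\downarrow0$.*

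*(ii) The map $t\mapsto v(t)\in L^2$ is bounded and weakly continuous, and $\nabla v\in L^2(\mathbb T\times(0,\infty))$. There is a pressure $p$, belonging to $L^2(0,\infty;L^r)$ for all $1<r<3/2$, such that in distributions*
$$
\partial_tv+v\cdot\nabla v-\Delta v+\nabla p=H\mu,\qquad\operatorname{div}v=0. \tag{1.4}
$$

*(iii) The map $t\mapsto\mathbf 1_{E(t)}$ is in $C^{1/2}([0,\infty);L^1)$. For all $\phi\in C^1$ and $0\le t_1<t_2$,*
$$
\Big[\int_{E(t)}\phi\,dx\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int_{E(t)}(\partial_t\phi+v\cdot\nabla\phi)\,dx\,dt+\int_{t_1}^{t_2}\!\!\int_{\partial^*E(t)}\phi\,H\cdot\nu_{E(t)}\,d\mathcal H^2dt ,
$$
*where $\nu_{E(t)}$ is the outer normal.*

*(iv) Put $m_t=k\,dx+\mu_t$ and $\mathcal D_t=|\nabla v|^2dx+|H|^2\mu_t$. For all smooth $\phi\ge0$ and $0\le t_1<t_2$,*
$$
\begin{aligned}
\Big[\int\phi\,dm_t\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\phi\,d\mathcal D_t\,dt
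\le{}&\int_{t_1}^{t_2}\!\!\int k(\partial_t\phi+\Delta\phi)+(k+p)v\cdot\nabla\phi\;dx\,dt\\
&+\int_{t_1}^{t_2}\!\!\int\partial_t\phi+(H+v^\perp)\cdot\nabla\phi\;d\mu_t\,dt .
\end{aligned}\tag{1.5}
$$

Write $\mathcal D=\mathcal D_t\,dt$ and $Q_r(x,t)=B_r(x)\times(t-r^2,t]$. Let $\mathcal P^1$ be the one-dimensional Hausdorff measure for the parabolic metric $\max(|x-y|,|t-s|^{1/2})$.

**Theorem 2 (partial regularity and Brakke's inequality).** *For the limit in Theorem 1 and a point $z_0\in\mathbb T\times(0,\infty)$, the following are equivalent.*

- *(a) There are $L,r_0>0$ such that $m_t(B_r(x))+\mathcal D(Q_r(x,t))\le Lr^2$ for all $(x,t)$ near $z_0$ and all $r\le r_0$.*
- *(b) In a neighbourhood of $z_0$, $v\in L^q(dx\,dt)$ for some $q>8$.*
- *(c) In a neighbourhood of $z_0$, $v\in L^q(dx\,dt+\mu)$ for every $q<\infty$.*

*Let $\mathcal R$ be the open set of such points, and let $S$ be its complement in $\mathbb T\times(0,\infty)$. Then*
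$$
\mathcal P^1(S)=0,\qquad S\subset\mathbb T\times(0,T_*]\quad\text{for some }T_*<\infty .
$$
*For all $0\le\phi\in C^1_c(\mathcal R)$ and all $0\le t_1<t_2$, Brakke's inequality holds:*
$$
\Big[\int\phi\,d\mu_t\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\partial_t\phi+(\nabla\phi-\phi H)\cdot(H+v^\perp)\;d\mu_t\,dt. \tag{1.6}
$$

In particular, the time projection of $S$ is bounded, relatively closed and $\mathcal H^{1/2}$-null. On each complementary interval, (1.6) holds on the whole torus.

By (b), $S$ contains only singularities of the fluid. A pinch-off of the interface near which $v$ stays bounded lies in $\mathcal R$.

We do not claim that $S$ is empty in three dimensions, or that (1.6) holds across it. Indeed, we do not know whether $H\cdot v$ is $\mu$-integrable near $S$. When there is no interface, the statement $\mathcal P^1(S)=0$ is the Caffarelli–Kohn–Nirenberg bound, by Serrin's criterion.

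**Corollary 3 (two dimensions).** *Under the hypotheses of [LT, Theorem 1.1] on $\mathbb T^2$, all conclusions of that theorem hold, with Brakke's inequality valid for all $0\le t_1<t_2$. In addition, for every compact interval $I\subset(0,\infty)$ and every $q<\infty$,*
$$
\sup_{t\in I}\ \sup_{x,\ 0<r\le1}\frac{\mu_t(B_r(x))}r<\infty,\qquad \int_I\int_{\mathbb T^2}|v|^q\,d\mu_t\,dt<\infty .
$$

Our $\mu_t$ is the measure denoted $\sigma^{-1}\mu_t$ in [LT].

The new bounds make the forcing subcritical. Statements (a), (c) and (1.6) are, locally, hypotheses (A2)–(A4) of Kasai and Tonegawa. Hence, by [KT, Theorem 3.2], in any open subset of $\mathcal R$ where $\mu_t$ has unit density for a.e. $t$, the interface is $C^{1,\varsigma}$ almost everywhere at almost every time, for each $\varsigma<1$.

### 1.4 Method

There are three new ingredients.

1. An elementary growth estimate bounds the diffuse surface energy in $L^2_tH^{-s}_x$ for some $s<1$ (Lemma 3.1). It replaces both the stream function and the Allen–Cahn action bound of [LT].
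2. Huisken's kernel [H] is a good test function for the sum of the kinetic and surface energies (Lemma 5.2). This permits an induction on scales as in [CKN].
3. Small dissipation forces the scaled energy to decay even when that energy is large (Lemma 5.4). The proof uses (1.5) on time intervals whose length is inversely proportional to the energy.

The idea of obtaining (1.6) by subtracting a kinetic energy identity from (1.5) is due to [LT].

Throughout, $C$ denotes absolute constants, while $C'$ may also depend on the solution and on other fixed quantities. $J_\kappa$ is spatial convolution with a standard radial mollifier $j_\kappa$ supported in $B_\kappa$.

## 2. Tools

We use four published results.

**(RS)** [RS, Theorems 4.1 and 5.1, Proposition 4.9, and the proof of Theorem 4.1]. In dimension $2$ or $3$, suppose that $\varepsilon_j\to0$, $u_j\in H^2$, $\sup_j\int(e_j+a_j)<\infty$ and $e_j\,dx\rightharpoonup\lambda$. Then $\lambda$ is an integral varifold of codimension one, and $N_j\,dx\rightharpoonup P^\perp\lambda$. Its mean curvature satisfies $\int\phi|H|^2d\lambda\le\liminf_j\int\phi a_j$ for continuous $\phi\ge0$.

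The convergence of $N_j$ combines varifold convergence with the vanishing of the discrepancy. The $H^2$ case follows from the smooth case by mollification.

**(Si)** [S, (1.3)], [KS, Appendix A]. An integral $2$-varifold $\lambda$ in $B_R$ with $H\in L^2(\lambda)$ satisfies
$$
\rho^{-2}\lambda(B_\rho)\le CR^{-2}\lambda(B_R)+C\int_{B_R}|H|^2d\lambda\qquad(0<\rho\le R).
$$

**(Br)** [B, Chapter 5]. For such a varifold, $PH=0$ almost everywhere.

**(MZ)** [MZ]. If $\lambda(B_\rho(y))\le L\rho^2$ for all balls in $\mathbb R^3$, then $\int|\psi|\,d\lambda\le CL\int|\nabla\psi|\,dx$ for $\psi\in C^1_c$. Consequently,
$$
\int|\varphi|^2d\lambda\le CL\|\varphi\|_{L^2}\|\nabla\varphi\|_{L^2}\qquad(\varphi\in H^1(\mathbb R^3)).
$$

Here and below, an $H^1$ function is evaluated through its precise representative $\lim_{\kappa\to0}J_\kappa\varphi$, which exists $\mathcal H^2$-a.e.

**Lemma 2.1.** *Let $v\in H^1(B_1;\mathbb R^3)$, and let $\lambda$ be a positive constant multiple of an integral $2$-varifold in $B_1$. Put*
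$$
m=\tfrac12|v|^2dx+\lambda,\qquad\Lambda=m(B_1)+\int_{B_1}|\nabla v|^2dx+\int_{B_1}|H|^2d\lambda ,
$$
*and assume $\Lambda<\infty$. Then*
$$
m(B_\rho(y))\le C\Lambda\rho^2\qquad(y\in B_{1/2},\ \rho\le\tfrac12), \tag{2.1}
$$
$$
\int_{B_{1/2}}|\varphi|^2dm\le C\Lambda\|\varphi\|_{L^2(B_{3/4})}\|\varphi\|_{H^1(B_{3/4})}, \tag{2.2}
$$
$$
\int_{B_{1/2}}|v|\,dm\le C\,m(B_1)^{1/2}\Lambda. \tag{2.3}
$$

*Proof.* The estimate (Si) is homogeneous in $\lambda$, and $\int_{B_\rho(y)}|v|^2\le C\rho^2\|v\|_{L^6(B_1)}^2\le C\rho^2\Lambda$. This proves (2.1). Hence the restriction of $m$ to $B_{1/2}$ satisfies the hypothesis of (MZ) with $L=C\Lambda$, and a cutoff gives (2.2). Taking $\varphi=v$ and using Cauchy–Schwarz gives (2.3). ∎

The next lemma is a form of the tangency argument of [MR, Proposition 3.3]; see also [T]. It requires no square integrability.

**Lemma 2.2.** *Let $\chi$ be the indicator of a set of locally finite perimeter in an open subset of $\mathbb R^4$, and let $\lambda=|D\chi|$. Let $Z$ be an $\mathbb R^4$-valued Radon measure whose divergence $\omega$ is a Radon measure. Write $Z=Z_0\lambda+Z^s$ with $Z^s$ singular to $\lambda$. Then $Z_0\cdot D\chi=0$.*

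*Proof.* By De Giorgi's structure theorem and differentiation of measures, $\lambda$-a.e. $z$ has the following properties: $\lambda$ has a tangent hyperplane $T$ at $z$; $z$ is a Lebesgue point of $Z_0$; $|Z^s|(B_r(z))=o(r^3)$; and $|\omega|(B_r(z))=O(r^3)$. For $\psi\in C_c^1(\mathbb R^4)$ it follows that
$$
\int_TZ_0(z)\cdot D\psi\,d\mathcal H^3=\lim_{r\to0}r^{-3}\!\int (D\psi)\Big(\frac{\cdot-z}r\Big)\cdot dZ=-\lim_{r\to0}r^{-2}\!\int\psi\Big(\frac{\cdot-z}r\Big)d\omega=0 .
$$
The tangential part of $Z_0(z)$ contributes nothing to the left side, and the normal derivative of $\psi$ on $T$ is arbitrary. Hence $Z_0(z)\in T$. ∎

## 3. The diffuse problem

### 3.1 Existence for fixed $\varepsilon$

We recall the standard construction; compare [LL]. Consider the Leray regularization
$$
\partial_tv+J_\kappa v\cdot\nabla v-\Delta v+\nabla p=J_\kappa f,\qquad\operatorname{div}v=0,\qquad\partial_tu+J_\kappa v\cdot\nabla u=-w/\varepsilon .
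$$
Its local smooth solution satisfies $|u|\le1$ by the maximum principle, and
$$
\partial_t(k+e)+\operatorname{div}(kJ_\kappa v+pv+f+NJ_\kappa v)-\Delta k+|\nabla v|^2+a=v\cdot J_\kappa f-f\cdot J_\kappa v. \tag{3.1}
$$
The right side has zero spatial integral, so the energy is nonincreasing. The energy bounds all spatial derivatives of $J_\kappa v$ and, by (1.1), of $J_\kappa f$. Linear parabolic estimates therefore extend the solution globally.

Uniformly in $\kappa$, both $v$ and $\nabla u$ are bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x\subset L^{10/3}_{t,x}$, and their time derivatives are bounded in $L^2_tH^{-3}_x$. By (1.1) and the Calderón–Zygmund inequality, $p$ is bounded in $L^{5/3}_{t,x}$. By Aubin–Lions, along a sequence $\kappa\to0$ the functions $v,u,\nabla u$ converge strongly in $L^3_{t,x}$. The functions $\nabla v,w$ converge weakly in $L^2$, and $p$ converges weakly in $L^{5/3}$.

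Tested with $\phi$, the right side of (3.1) equals $\iint f\cdot(J_\kappa(\phi v)-\phi J_\kappa v)$. This tends to zero, because $f$ is bounded in $L^2_tL^1_x$ and
$$
|J_\kappa(\phi v)-\phi J_\kappa v|\le C'\kappa J_\kappa|v|\le C'\kappa^{1/2}\|v(t)\|_{L^6}.
$$
Thus the limit solves (1.2), and it satisfies (1.3) by lower semicontinuity.

### 3.2 A negative Sobolev bound

**Lemma 3.1.** *There is an absolute $s\in(0,1)$ with the following property. Let $u\in H^2(\mathbb T)$ with $|u|\le1$, and put $\mathcal E=\int e$ and $\alpha=\int a$. Then every measurable $g$ with $|g|\le e$ satisfies*
$$
\|g\|_{H^{-s}}^2\le C\,\mathcal E\,(1+\mathcal E+\alpha).
$$

*Proof.* We show that, for an absolute $\gamma\in(1,2)$,
$$
\int_{B_r(x)}e\le C(1+\mathcal E+\alpha)\,r^\gamma\qquad(x\in\mathbb T,\ 0<r\le1). \tag{3.2}
$$
This suffices. Choose $s<1$ with $3-2s<\gamma$. The periodic kernel of $(1-\Delta)^{-s}$ is bounded by $C|x|^{2s-3}$, where $|x|$ is the distance to $0$ in $\mathbb T$. Hence $\|g\|^2_{H^{-s}}\le C\iint|x-y|^{2s-3}e(x)e(y)\,dx\,dy$. Summing (3.2) over dyadic annuli proves the lemma.

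*Step 1: scale $\varepsilon$.* On $B_2$ put $U(y)=u(x+\varepsilon y)$ and $V(y)=\varepsilon w(x+\varepsilon y)$. Then $\Delta U=W'(U)-V$ and $\int_{B_2}V^2\le\sigma\alpha$. The interior $H^2$ estimate gives $\|\nabla U\|_{L^6(B_1)}^2\le C(1+\alpha)$. By Hölder's inequality, $\int_{B_r(x)}e\le C(1+\alpha)r^2$ for $r\le\varepsilon$. This proves (3.2) for such $r$.

Next let $h$ be harmonic in $B_2$ with the boundary values of $U$. Then $|h|\le1$. Since $(W')^2\le16W$ on $[-1,1]$,
$$
\|U-h\|_{H^1(B_2)}^2\le C\int_{B_2}\big(W(U)+V^2\big).
$$
The gradient estimate for the nonnegative harmonic functions $1\pm h$ gives
$$
|\nabla h|\le C(1-|h|)\le C\big(\sqrt{W(U)}+|U-h|\big)\quad\text{in }B_1 .
$$
Therefore $\int_{B_1}|\nabla U|^2\le C\int_{B_2}(W(U)+V^2)$. With $b=W(u)/(\sigma\varepsilon)$, this says
$$
\int_{B_\varepsilon(x)}e\le C\int_{B_{2\varepsilon}(x)}(b+\varepsilon^2a). \tag{3.3}
$$

*Step 2: larger scales.* By translation it suffices to treat balls centred at $0$. Put $\ell(x)=(|x|^2+\varepsilon^2)^{1/2}$ and $\mathcal I=\int e\,\ell^{-\gamma}$. The function $\ell$ changes by at most a factor $3$ over distances at most $2\varepsilon$. Multiply (3.3) by $\ell(x)^{-\gamma}$ and integrate in $x$. Since $\varepsilon^2\ell^{-\gamma}\le1$, we obtain
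$$
\mathcal I\le C_0\Big(\int b\,\ell^{-\gamma}+\alpha\Big) \tag{3.4}
$$
with one absolute $C_0\ge2$ for all $\gamma\in[1,2]$. Fix $\gamma=1+1/C_0$.

Test the first identity in (1.1) with $X=\zeta(x)\,x\,\ell^{-\gamma}$, where $\zeta\in C_c^\infty(B_1;[0,1])$ equals $1$ on $B_{1/2}$. Since $N\ge0$ and $\operatorname{tr}N=2(e-b)$, on $B_{1/2}$ we have
$$
(eI-N):\nabla X\ge\big((3-\gamma)e-\operatorname{tr}N\big)\ell^{-\gamma}=\big(2b-(\gamma-1)e\big)\ell^{-\gamma}.
$$
Outside $B_{1/2}$, both sides are bounded in absolute value by $Ce$. Using (3.4), (1.1) and $\ell\le2$, we get
$$
\frac{\mathcal I}{C_0}-2\alpha\le\int\big(2b-(\gamma-1)e\big)\ell^{-\gamma}\le C\mathcal E+\int|f|\,\ell^{1-\gamma}\le C\mathcal E+C(\alpha\mathcal I)^{1/2}.
$$
Thus $\mathcal I\le C(\mathcal E+\alpha)$. For $r\ge\varepsilon$ we have $\ell\le\sqrt2\,r$ on $B_r$, and (3.2) follows. ∎

## 4. Proof of Theorem 1

We pass to subsequences without relabelling. Put $\alpha_\varepsilon(t)=\int a_\varepsilon(t)\,dx$, and let $M\ge1$ bound the initial energies. Testing (1.3) with functions of time gives
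$$
\operatorname*{ess\,sup}_{t>0}\int(k_\varepsilon+e_\varepsilon)\,dx\le M,\qquad\int_0^\infty\big(\|\nabla v_\varepsilon\|_{L^2}^2+\alpha_\varepsilon\big)dt\le M. \tag{4.1}
$$

**Step 1: the fluid.** By (1.1) and (4.1), $g_\varepsilon=f_\varepsilon-v_\varepsilon\cdot\nabla v_\varepsilon$ has norm at most $CM$ in $L^2(0,\infty;L^1)$. We have $\Delta p_\varepsilon=\operatorname{div}g_\varepsilon$, and the gradient of the periodic Green function lies in $L^r$ for $r<3/2$. Hence $p_\varepsilon$ is bounded in $L^2(0,\infty;L^r)$, and $p_\varepsilon\rightharpoonup p$ there, for $1<r<3/2$.

Also $\partial_tv_\varepsilon$ is bounded in $L^2_tH^{-3}_x$. Aubin–Lions and interpolation give
$$
v_\varepsilon\to v\quad\text{strongly in }L^2_tH^s_x,\ L^2_tL^4_x\text{ and }L^3_{t,x},\quad\text{and weakly in }L^2_tH^1_x, \tag{4.2}
$$
where $s<1$ is the exponent of Lemma 3.1. In particular $(k_\varepsilon+p_\varepsilon)v_\varepsilon\to(k+p)v$ against smooth test functions.

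**Step 2: the surface measures.** Lemma 3.1 and (4.1) show that
$$
e_\varepsilon\text{ and }N_\varepsilon\text{ are bounded in }L^2_tH^{-s}_x . \tag{4.3}
$$
Hence $|v_\varepsilon|e_\varepsilon$ is bounded in $L^1_{t,x}$, and so is the whole flux in (1.3).

For smooth $\psi(x)\ge0$, the bounded function $t\mapsto\int\psi(k_\varepsilon+e_\varepsilon)\,dx$ therefore has its distributional derivative bounded above by a function bounded in $L^1_t$. Thus it is bounded in $BV$ on bounded intervals. Apply $BV$ compactness for a countable dense set of $\psi$, and use that $k_\varepsilon(t)\to k(t)$ in $L^1$ for a.e. $t$. This gives measures $\mu_t$ with $e_\varepsilon(t)\,dx\rightharpoonup\mu_t$ for a.e. $t$. By dominated convergence, $e_\varepsilon\,dx\,dt\rightharpoonup\mu$.

By Fatou's lemma, $\liminf\alpha_\varepsilon(t)<\infty$ for a.e. $t$. At these times $\mu_t$ is integral, by (RS). We choose $P$ and $H$ jointly Borel, which is possible because they are obtained from $\mu_t$ by blow-up and differentiation.

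Let $\phi\ge0$ be continuous and let $\beta>0$. At a.e. time, apply (RS) along a subsequence realizing $\liminf\int(\phi+\beta)a_\varepsilon\,dx$. Then use Fatou's lemma and let $\beta\to0$. This gives
$$
\int\phi|H|^2d\mu\le\liminf_{\varepsilon\to0}\iint\phi\,a_\varepsilon . \tag{4.4}
$$

We next use the time truncation of [MR, LT]. For a continuous compactly supported matrix field $\Xi$, put
$$
d_\varepsilon(t)=\Big|\int\Xi:N_\varepsilon\,dx-\int\Xi:P^\perp d\mu_t\Big|.
$$
These functions are uniformly bounded. For each $L$, (RS) gives $d_\varepsilon\mathbf 1_{\{\alpha_\varepsilon\le L\}}\to0$ a.e., while $|\{\alpha_\varepsilon>L\}|\le M/L$. Hence $\int d_\varepsilon\,dt\to0$. With (1.1), this gives, against smooth test functions,
$$
N_\varepsilon\to P^\perp\mu,\qquad f_\varepsilon\to\operatorname{div}(P\mu)=H\mu .
$$
Equation (1.4), with initial value $v_0$, follows. Since $\partial_tv\in L^2_tH^{-3}_x$, the velocity has a weakly continuous representative. This proves (ii).

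**Step 3: the transport flux.** By (4.3), $N_\varepsilon\rightharpoonup P^\perp\mu_t$ in $L^2_tH^{-s}_x$. For a.e. $t$, the pairing of $P^\perp\mu_t$ with an $H^1$ field equals the integral of its precise representative. Indeed, the two agree on smooth fields, and both are continuous on $H^1$ by (2.2).

By (2.3), $v\in L^1(\mu)$ on bounded time intervals. The strong convergence in (4.2) now gives
$$
\iint N_\varepsilon v_\varepsilon\cdot\nabla\phi\,dx\,dt\to\int v^\perp\cdot\nabla\phi\,d\mu .
$$
Together with (4.4), this lets us pass to the limit in (1.3). We obtain the distributional form of (1.5), with initial term $m_0=\frac12|v_0|^2dx+\mu_0$.

**Step 4: the phase.** Let $\chi_\varepsilon=\sigma^{-1}\int_{-1}^{u_\varepsilon}\sqrt{2W}$. Then
$$
|\nabla\chi_\varepsilon|\le e_\varepsilon,\qquad \partial_t\chi_\varepsilon+v_\varepsilon\cdot\nabla\chi_\varepsilon=h_\varepsilon,\qquad h_\varepsilon^2\le2a_\varepsilon e_\varepsilon .
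$$
Thus $\chi_\varepsilon$ is bounded in space-time $BV$ on bounded intervals, and it converges in $L^1_{t,x}$. Since $\int W(u_\varepsilon)\,dx\le\sigma M\varepsilon$, the limit is an indicator $\chi(\cdot,t)=\mathbf 1_{E(t)}$, and $u_\varepsilon\to2\chi-1$. Lower semicontinuity gives $|\nabla\chi(t)|\le\mu_t$ for a.e. $t$.

The bound $|\iint\phi h_\varepsilon|^2\le2M\iint\phi^2e_\varepsilon$ yields $h\in L^2(\mu)$, with $\int h^2d\mu\le2M$, such that weakly
$$
\partial_t\chi+\operatorname{div}(\chi v)=h\mu,\qquad\chi(0)=\mathbf 1_{E_0}. \tag{4.5}
$$

Since $\operatorname{div}v=0$,
$$
J_\kappa\operatorname{div}(\chi v)(x)=\int\nabla j_\kappa(x-y)\cdot v(y)\,\big(\chi(y)-\chi(x)\big)\,dy .
$$
As $\|\chi(\cdot+y)-\chi\|_{L^2}^2\le M|y|$, this function has $L^1$ norm at most $CM\kappa^{-1/2}$. Also $\|J_\kappa\chi-\chi\|_{L^1}\le M\kappa$. So for almost all $t_1<t_2$, and also for $t_1=0$, with $\tau=t_2-t_1\le1$,
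$$
\|\chi(t_2)-\chi(t_1)\|_{L^1}\le CM\big(\kappa+\tau\kappa^{-1/2}+\tau^{1/2}\big).
$$
The choice $\kappa=\tau^{1/2}$ gives the $C^{1/2}$ representative.

It remains to identify $h$. Mollifying $v$ and using (2.2) gives $\operatorname{div}(\chi v)=v\cdot\nabla\chi$. By (4.5), $\lambda=|D_{x,t}\chi|$ is therefore absolutely continuous with respect to $\mu$. In particular $d\mu/d\lambda>0$ holds $\lambda$-a.e.

By Step 3, the vector measure
$$
Z=(H+v^\perp,\,1)\,\mu+\big((k+p)v-\nabla k,\ k\big)\,dx\,dt
$$
has nonpositive space-time divergence in $\{t>0\}$. Its divergence is thus a Radon measure. Lebesgue measure is singular to $\lambda$, so Lemma 2.2 gives
$$
\partial_t\chi+(H+v^\perp)\cdot\nabla\chi=0 .
$$
Since $|\nabla\chi(t)|\le\mu_t$, the tangent planes of $\partial^*E(t)$ and $\mu_t$ agree a.e. on $\partial^*E(t)$. Hence $v^\perp\cdot\nabla\chi=v\cdot\nabla\chi$, and so $h\mu=-H\cdot\nabla\chi$. Together with (4.5) and continuity in time, this proves (iii).

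**Step 5: every time.** For smooth $\phi\ge0$, let $R_\phi(t)$ be the time integrand on the right of (1.5), minus $\int\phi\,d\mathcal D_t$. By Step 3, the function $t\mapsto\int\phi\,dm_t-\int_0^tR_\phi$ agrees a.e. with a nonincreasing function bounded above by $\int\phi(\cdot,0)\,dm_0$.

Consequently $m_t$ has a weak essential left limit at every $t>0$. Redefine $m_t$ to be this limit. This changes $m_t$ only on a null set of times, and (1.5) now holds for all $0\le t_1<t_2$.

Define $\mu_t=m_t-\frac12|v(t)|^2dx$ for every $t$. Weak continuity of $v$, continuity of $\chi$ and lower semicontinuity give $\mu_t\ge|\nabla\chi(t)|$. In particular, every limit point of $\mu_t$ as $t\downarrow0$ dominates $\mu_0$. On the other hand, $m_t(\mathbb T)\le m_0(\mathbb T)$ and $v(t)\rightharpoonup v_0$ give $\limsup_{t\downarrow0}\mu_t(\mathbb T)\le\mu_0(\mathbb T)$. Hence $\mu_t\rightharpoonup\mu_0$. ∎

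## 5. Proof of Theorem 2

### 5.1 Scale-invariant quantities

Fix a centre $z_0=(x_0,t_0)$ and consider radii $r\le1$ with $r^2<t_0$. Let $I_r=(t_0-r^2,t_0]$ and $Q_r=B_r\times I_r$, and let $p_{B_r}(t)$ be the spatial mean of $p$ on $B_r$. Define
$$
A(r)=\frac1r\sup_{t\in I_r}m_t(B_r),\qquad\delta(r)=\frac{\mathcal D(Q_r)}r,\qquad\Pi(r)=r^{-3/2}\|p-p_{B_r}\|_{L^2(I_r;L^{6/5}(B_r))},
$$
$$
Y=A+\delta+\Pi,\qquad F(r)=\frac1{r^2}\int_{I_r}\Big(\int_{B_{r/2}}|v|\,dm_t+\int_{B_{r/2}}|p-p_{B_r}||v|\,dx\Big)dt .
$$
Starred quantities refer to $Q_r^*=B_r\times(t_0-r^2,t_0+r^2)$.

If a cylinder of radius $\rho$ lies in one of radius $r$, each of either type, then
$$
Y(\text{small cylinder})\le2(r/\rho)^{3/2}\,Y(\text{large cylinder}). \tag{5.1}
$$
The global bounds give $A(r)\le M/r$ and $Y(r),Y^*(r)\le CMr^{-3/2}$.

These quantities, as well as (1.4) and (1.5), are invariant under the rescaling $x=x_0+ry$, $t=t_0+r^2t'$,
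$$
\tilde v=rv,\qquad\tilde p=r^2p,\qquad\tilde\mu_{t'}(B)=r^{-1}\mu_t(x_0+rB).
$$
The rescaled measure is a constant multiple of an integral varifold, so Lemma 2.1 and (Br) still apply. We may therefore prove each local estimate at unit scale with centre $(0,0)$. There we write
$$
\Lambda(t)=m_t(B_1)+\mathcal D_t(B_1).
$$
From (2.3), $\|v(t)\|_{L^6(B_1)}^2\le C\Lambda(t)$ and $\int_{I_1}\Lambda\le A(1)+\delta(1)$, we get
$$
F(r)\le CY(r)^{3/2}. \tag{5.2}
$$
The total force $g_t=H\mu_t-(v\cdot\nabla v)\,dx$ satisfies, for a.e. $t$ and every ball $B$,
$$
\Delta p=\operatorname{div}g_t,\qquad|g_t|(B)\le C\,m_t(B)^{1/2}\mathcal D_t(B)^{1/2}. \tag{5.3}
$$

**Lemma 5.1.** *For $\theta\le\frac12$,*
$$
\Pi(\theta r)\le C\theta^2\Pi(r)+C\theta^{-3/2}\big(A(r)\delta(r)\big)^{1/2}.
$$
*The same holds for the starred quantities.*

*Proof.* Let $r=1$. Let $p_1$ be the convolution of $g_t|_{B_1}$ with the gradient of the Newtonian kernel. Since $|x|^{-2}\in L^{6/5}_{\rm loc}$, we have $\|p_1\|_{L^{6/5}(B_1)}\le C|g_t|(B_1)$. The function $p_2=p-p_{B_1}-p_1$ is harmonic in $B_1$, so
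$$
\|p_2-(p_2)_{B_\theta}\|_{L^{6/5}(B_\theta)}\le C\theta^{7/2}\|p_2\|_{L^{6/5}(B_1)}.
$$
Take $L^2$ norms in time and use (5.3). ∎

### 5.2 A coupled monotonicity estimate

**Lemma 5.2.** *Let $r_j=2^{-j}R$ and $X_n=\max_{0\le j\le n}Y(r_j)/r_j$. Then*
$$
X_n\le CX_0+C\sum_{j<n}\frac{F(r_j)}{r_j}.
$$

*Proof.* Let $R=1$. By (5.1) we may assume $n\ge2$. For $t\le0$ put $\tau=r_n^2-t$ and
$$
K=\tau^{-1}e^{-|x|^2/(4\tau)},\qquad\phi=\zeta^2K .
$$
Here $\zeta$ is a fixed smooth cutoff with values in $[0,1]$, equal to $1$ on $Q_{1/4}$ and compactly supported in $Q_{1/2}$. Define
$$
\mathcal L\phi=\partial_t\phi+P:\nabla^2\phi+\frac{|P^\perp\nabla\phi|^2}\phi ,
$$
with quotients set to zero where $\phi=0$. The first variation identity $\int(P:\nabla^2\phi+H\cdot\nabla\phi)\,d\mu_t=0$ and (Br) give, for a.e. $t$,
$$
\int\big(\partial_t\phi+H\cdot\nabla\phi-\phi|H|^2\big)d\mu_t=\int\Big(\mathcal L\phi-\phi\Big|H-\frac{P^\perp\nabla\phi}\phi\Big|^2\Big)d\mu_t. \tag{5.4}
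$$
Direct computation gives Huisken's identity and a favourable sign for the kinetic term:
$$
\mathcal LK=0,\qquad(\partial_t+\Delta)K=-\frac K{2\tau}\le0 .
$$
Outside $Q_{1/4}$, the function $K$, its derivatives up to second order, and $|\nabla K|^2/K$ are bounded independently of $n$. Hence $\mathcal L\phi\le C$ and $(\partial_t+\Delta)\phi\le C$ everywhere.

To estimate the remaining terms of (1.5), put $\zeta_j(x,t)=\zeta(x/r_j,t/r_j^2)$. Write $\phi=\sum_{j<n}\phi_j$, where
$$
\phi_j=(\zeta_j^2-\zeta_{j+1}^2)K\quad(j<n-1),\qquad\phi_{n-1}=\zeta_{n-1}^2K .
$$
Each $\phi_j$ is supported in $Q_{r_j/2}$, and $|x|+\sqrt\tau\ge r_j/8$ on its support. Since $|\nabla^iK|\le C(|x|+\sqrt\tau)^{-2-i}$ for $i=0,1$, we have $|\nabla\phi_j|\le Cr_j^{-3}$.

Because $\operatorname{div}v=0$, we may replace $p$ by $p-p_{B_{r_j}}$ in the term containing $\nabla\phi_j$. The terms $(k+p)v\cdot\nabla\phi_j\,dx$ and $v^\perp\cdot\nabla\phi_j\,d\mu_t$ therefore contribute at most $CF(r_j)/r_j$.

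Now (1.5) and (5.4) give, for every $t\in I_{r_n}$,
$$
\int\phi\,dm_t+\int_{-1/4}^t\Big(\int\phi|\nabla v|^2dx+\int\phi\Big|H-\frac{P^\perp\nabla\phi}\phi\Big|^2d\mu_{t'}\Big)dt'\le CA(1)+C\sum_{j<n}\frac{F(r_j)}{r_j}.
$$
On $Q_{r_n}$ we have $\phi\ge r_n^{-2}/4$ and $|\nabla\phi|/\phi\le1/r_n$. The first term on the left thus controls $A(r_n)/r_n$. Since $\int_{Q_{r_n}}r_n^{-2}\,d\mu\le r_nA(r_n)$, the three terms together also control $\delta(r_n)/r_n$. Hence
$$
\frac{A(r_n)+\delta(r_n)}{r_n}\le CA(1)+C\sum_{j<n}\frac{F(r_j)}{r_j}. \tag{5.5}
$$

Finally put $\pi_j=\Pi(r_j)/r_j$. Lemma 5.1 with $\theta=2^{-l}$, for a large absolute integer $l$, gives
$$
\pi_{j+l}\le\tfrac12\pi_j+C\,\frac{A(r_j)+\delta(r_j)}{r_j}.
$$
By (5.1), $\pi_j\le CX_0$ for $j<l$. Iterating and using (5.5) completes the proof. ∎

**Lemma 5.3.** *There is an absolute $\eta_0\in(0,1)$ such that $Y(R)\le\eta_0$ implies $Y(r)\le Cr/R$ for all $r\le R$. Consequently, if $Y^*(\rho)\le\eta_0/6$ for some $\rho$, then (a) holds at $z_0$.*

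*Proof.* Let $R=1$. By (5.2), $F(r_j)/r_j\le Cr_j^{1/2}X_j^{3/2}$. Lemma 5.2 then gives
$$
X_n\le C_1\eta_0+C_1X_{n-1}^{3/2}
$$
with an absolute $C_1\ge1$. Choose $\eta_0$ so that $(2C_1\eta_0)^{3/2}\le\eta_0$. By induction $X_n\le2C_1\eta_0$ for all $n$, and (5.1) covers the intermediate radii.

For the second assertion, let $z\in Q^*_{\rho/2}(z_0)$. Then $Q_{\rho/2}(z)\subset Q^*_\rho(z_0)$. By (5.1), the first assertion applies at $z$ with $R=\rho/2$, and this gives (a). ∎

### 5.3 The size of the singular set

Put $\Phi=A^*+\Pi^*$. The next lemma requires no bound on $\Phi$.

**Lemma 5.4.** *There are absolute $\theta\in(0,\frac14)$ and $\eta\in(0,\eta_0/12)$ such that*
$$
\delta^*(r)\le\eta\quad\Longrightarrow\quad\Phi(\theta r)\le\tfrac12\Phi(r)+\tfrac1{48}\eta_0 .
$$

*Proof.* Let $r=1$, write $A=A^*(1)$, and set
$$
\tau=\frac\eta{A+2\eta}\le\frac12 .
$$
Fix $t\in(-\theta^2,\theta^2)$. Then $(t-\tau,t)\subset(-1,1)$ and
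$$
\int_{t-\tau}^t\Lambda\le\tau A+\eta<2\eta. \tag{5.6}
$$
So there is a time $t_1\in(t-\tau,t)$ at which Lemma 2.1 applies and $\Lambda(t_1)\le2\eta/\tau=2A+4\eta$.

Apply (1.5) on $[t_1,t]$ with a time-independent cutoff $\phi\in C_c^\infty(B_{2\theta};[0,1])$ such that $\phi=1$ on $B_\theta$ and $|\nabla^i\phi|\le C\theta^{-i}$ for $i=1,2$. We estimate each term.

- By (2.1), $\int\phi\,dm_{t_1}\le C\theta^2(A+\eta)$.
- We have $\int H\cdot\nabla\phi\,d\mu_{t'}=-\int P:\nabla^2\phi\,d\mu_{t'}$. This term and $\int k\Delta\phi\,dx$ are bounded by $C\theta^{-2}m_{t'}(B_{2\theta})\le C\Lambda(t')$. By (5.6), they contribute at most $C\eta$.
- By (2.3) and (5.6), the terms $kv\cdot\nabla\phi$ and $v^\perp\cdot\nabla\phi$ contribute at most $C\theta^{-1}A^{1/2}\eta$.
- By (5.6), $\|v\|_{L^2(t_1,t;L^6(B_1))}\le C\eta^{1/2}$. After subtracting $p_{B_1}$, the pressure contributes at most $C\theta^{-1}\Pi^*(1)\eta^{1/2}$.

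The sum of these bounds dominates $m_t(B_\theta)$. Divide by $\theta$, take the supremum over $t$, and add the starred form of Lemma 5.1. This gives
$$
\Phi(\theta)\le C\theta\,\Phi(1)+C\theta^{-2}\eta^{1/2}\big(1+\Phi(1)\big).
$$
Choose first $\theta$ and then $\eta$ small. ∎

For now, let $S$ be the set where (a) fails. Iterating Lemma 5.4 shows that (a) holds at $z_0$ whenever, for some $r$ and $n$,
$$
\delta^*(\theta^jr)\le\eta\quad(0\le j\le n),\qquad 2^{-n}\Phi(r)\le\eta_0/24. \tag{5.7}
$$
Indeed, these conditions give $\Phi(\theta^nr)\le\eta_0/12$. Hence $Y^*(\theta^nr)\le\eta_0/6$, and Lemma 5.3 applies.

Thus every $z\in S$ has arbitrarily small radii $r$ with $\mathcal D(Q_r^*(z))>\eta r$. The cylinders $Q_r^*$ are the balls of the parabolic metric. Vitali's covering lemma gives $\mathcal P^1(S)\le C\mathcal D(U)$ for every open $U\supset S$, and therefore
$$
\mathcal P^1(S)\le C\,\mathcal D(S)<\infty .
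$$
It follows that the time projection of $S$ is Lebesgue null. Since $\mathcal D=\mathcal D_t\,dt$, we get $\mathcal D(S)=0$, and hence $\mathcal P^1(S)=0$.

For $t_0>1$ we have $\Phi(1)\le CM$. Fix $n$ so that the second condition in (5.7) holds with $r=1$ at all such centres. Since $\mathcal D(\{t>t_0-1\})\to0$ as $t_0\to\infty$, the first condition holds for all large $t_0$, uniformly in $x_0$. So $S$ is bounded in time.

### 5.4 Equivalence of (a), (b) and (c)

Clearly (c) implies (b).

**(a) implies (c).** Let $g=g_t\,dt$. By (a) and (5.3), there are a cylinder $U$ around $z_0$ and a radius $r_0$ such that
$$
|g|(Q_r(z))\le C'r^3\qquad(z\in U,\ r\le r_0).
$$
Duhamel's formula for (1.4) reads
$$
v(t)=e^{t\Delta}v_0+\int_0^tO_{t-t'}*g_{t'}\,dt'.
$$
Here $O_t=\Gamma_tI+\int_t^\infty\nabla^2\Gamma_{t'}\,dt'$ is the Oseen kernel and $\Gamma$ is the periodic heat kernel. On bounded time intervals, $|O_t(x)|\le C'(|x|+\sqrt t)^{-3}$. With $r_j=2^{-j}r_0$, it follows that for Lebesgue-a.e. $z\in U$,
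$$
|v(z)|\le G(z):=C'+C'\sum_{j\ge0}G_j(z),\qquad G_j(z)=r_j^{-3}|g|(Q_{r_j}(z))\le C'.
$$

Let $\lambda$ be the restriction of $dx\,dt+\mu$ to a smaller concentric cylinder $U'$. By (a), $\lambda(Q_r^*(z))\le C'r^4$ for all $z$ and $r$. Since $|g|$ is finite on bounded time intervals, Fubini's theorem gives $\int G_j\,d\lambda\le C'r_j$. Interpolating with the uniform bound gives $\|G_j\|_{L^q(\lambda)}\le C'r_j^{1/q}$, and so
$$
\|G\|_{L^q(\lambda)}\le C'q\qquad(1\le q<\infty).
$$
The same estimate holds uniformly for all small spatial translates of $\lambda$. Since $|J_\kappa v|\le J_\kappa G$ on $U'$ for a.e. time, Minkowski's inequality gives $\|J_\kappa v\|_{L^q(\lambda)}\le C'q$ for small $\kappa$. Fatou's lemma proves (c).

**(b) implies (a).** Suppose $v\in L^q(Q^*_{2R}(z_0))$ with $8<q<\infty$ and $R$ small. Let $z\in Q_R^*(z_0)$ and $r\le R$, and rescale $Q_r(z)$ to $Q_1$. The rescaled solution satisfies
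$$
\|v\|_{L^q(Q_1)}\le C'r^{1-5/q},\qquad A(1)\le M/r .
$$
For $\kappa\le\frac14$ we have $|J_\kappa v|\le C\kappa^{-3/q}\|v(t)\|_{L^q(B_1)}$ on $B_{1/2}$. On $B_{3/4}$, the function $v-J_\kappa v$ has $L^2$ norm at most $C\kappa\Lambda^{1/2}$ and $H^1$ norm at most $C\Lambda^{1/2}$. By (2.2),
$$
\int_{B_{1/2}}|v|\,dm_t\le C\kappa^{-3/q}\|v(t)\|_{L^q(B_1)}A(1)+C\kappa^{1/2}A(1)^{1/2}\Lambda(t).
$$
The pressure part of $F(1)$ is at most $C\,\Pi(1)\|v\|_{L^q(Q_1)}$.

Choose $\beta=(q-8)/(q+6)$ and $\kappa=r^{1+2\beta}/4$. Then $\kappa^{-3/q}r^{1-5/q}$ and $\kappa^{1/2}r^{-1/2}$ are both at most $Cr^\beta$. In the original variables we obtain
$$
F(r)\le C'r^\beta Y(r).
$$
Lemma 5.2 now gives $X_n\le CX_0+C'\sum_{j<n}r_j^\beta X_j$. Since $\sum_j r_j^\beta<\infty$ and $X_0\le CMR^{-5/2}$, the discrete Gronwall inequality bounds $X_n$ uniformly in $n$ and $z$. This proves (a).

### 5.5 Brakke's inequality

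By approximation in $C^1$, we may assume $0\le\phi\in C_c^\infty(\mathcal R)$. Let $\mathcal K\subset\mathcal R$ be a compact neighbourhood of its support, with time slices $\mathcal K_t$. By (a), compactness and (MZ),
$$
\int_{\mathcal K_t}|\varphi|^2dm_t\le C'\|\varphi\|^2_{H^1(\mathbb T)} \tag{5.8}
$$
uniformly in $t$. Taking $\varphi=v(t)$ shows that $v\in L^4(\mathcal K;dx\,dt)\cap L^2(\mathcal K;\mu)$.

Apply $J_\kappa$ to (1.4). Since $v$ is weakly continuous, $J_\kappa v$ is absolutely continuous in time. Multiply by $\phi J_\kappa v$ and integrate over $\mathbb T\times[t_1,t_2]$. As $\kappa\to0$:

- $J_\kappa v(t)\to v(t)$ in $L^2$ for every $t$;
- $J_\kappa v\to v$ in $L^2_tH^1_x$, and hence in $L^2_tL^6_x$;
- $J_\kappa(v\otimes v)\to v\otimes v$ in $L^2$ on the support of $\phi$;
- $J_\kappa p\to p$ in $L^2_tL^{6/5}_x$;
- $J_\kappa(\phi J_\kappa v)\to\phi v$ in $L^2_tH^1_x$, and hence in $L^2(\mu)$ by (5.8).

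Using $\operatorname{div}J_\kappa v=0$ and passing to the limit, we obtain the equality
$$
\begin{aligned}
\Big[\int\phi k\,dx\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\phi|\nabla v|^2dx\,dt
={}&\int_{t_1}^{t_2}\!\!\int k(\partial_t\phi+\Delta\phi)+(k+p)v\cdot\nabla\phi\;dx\,dt\\
&+\int_{t_1}^{t_2}\!\!\int\phi\,H\cdot v\,d\mu_t\,dt .
\end{aligned}
$$
Subtract it from (1.5). Since $H\cdot v=H\cdot v^\perp$ by (Br), the result is (1.6). This completes the proof of Theorem 2. ∎

## 6. Proof of Corollary 3

On $\mathbb T^2$, the system (1.2) has global smooth solutions [LT, Proposition 2.1]. Extend them to $\mathbb T$ independently of $x_3$, with zero third velocity component. The extensions are suitable weak solutions, so Theorems 1 and 2 apply.

The limit is invariant under translations in $x_3$. Hence $S$ is a union of circles, each contained in a time slice. Such a circle has positive $\mathcal P^1$ measure. Therefore $S=\emptyset$.

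The three-dimensional surface measure is the product of the two-dimensional limit measure with $dx_3$. By (RS) in dimension two, the planar factor is an integral $1$-varifold for a.e. $t$, and it has the same mean curvature and normal projection as the product. Test functions independent of $x_3$ now give the planar versions of Theorem 1, and of (1.6) for $t_1>0$. The two displayed bounds of the corollary follow from (a) and (c) by compactness.

The gradient of the planar Green function lies in $L^r$ for $r<2$. So (5.3) gives $p\in L^2_tL^r_x$ for $1<r<2$.

Finally, in two dimensions $v\in L^2(\mu)$ up to $t=0$, by [LT, Lemma 4.2]. Since $\mu_t\rightharpoonup\mu_0$, we may let $t_1\downarrow0$ in (1.6). ∎
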